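\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\CC{{\mathbb C}}
\def\Oc{{\mathcal O}}
\def\Fc{{\mathcal F}}
\def\Lc{{\mathcal L}}
\def\Mc{{\mathcal M}}
\def\Nc{{\mathcal N}}
\def\Vc{{\mathcal V}}
\def\Zc{{\mathcal Z}}
\def\Tor{{\rm Tor}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{Conjecture}[Theorem]{Conjecture}

\begin{document}

\title{Toric ideals of lattice polytopes without short edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equations and the syzygies of a lattice polytope in terms of the lengths of its edges.
We prove that the toric ring of a smooth polytope is Koszul if each of its faces that is an $m$-simplex has edges of length at least $2m$.
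Hence B{\o}gvad's conjecture holds, in every dimension, for all smooth polytopes having neither a triangular $2$-face nor an edge of length one.
If edges of length one are allowed, then the toric ideal is still generated in degree at most three.
We also prove that an arbitrary lattice polytope of dimension $d$ whose edges have length at least $(p+1)d$ satisfies Property $N_p$.
All results hold over every field.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Terminology}

Throughout, $K$ is a field of arbitrary characteristic and $P\subset\RR^d$ is a $d$-dimensional polytope with vertices in $\ZZ^d$, where $d\ge1$.
The {\em edge vectors} at a vertex $v$ are the primitive lattice vectors pointing from $v$ along the edges of $P$.
The {\em length} of an edge is the number of its lattice points minus one.
We call $P$ {\em smooth} if the edge vectors at each vertex form a basis of $\ZZ^d$.
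We call $P$ {\em IDP} if, for all $k\ge1$, each lattice point of $kP$ is a sum of $k$ lattice points of $P$.

Let
$$
R_P=\bigoplus_{k\ge0}\ \bigoplus_{u\in kP\cap\ZZ^d}K\,t^ut_0^k\ \subset\ K[t_1^{\pm1},\dots,t_d^{\pm1},t_0],
$$
graded by $k$, and let $S=K[x_a : a\in P\cap\ZZ^d]$.
The {\em toric ideal} $I_P$ is the kernel of the map $S\to R_P$ given by $x_a\mapsto t^at_0$, and the {\em toric ring} is its image.
This map is surjective exactly when $P$ is IDP.
We say that $P$ satisfies {\em Property $N_p$} if it is IDP and $\Tor_i^S(R_P,K)_k=0$ for all $1\le i\le p$ and $k\ge i+2$.
Thus $N_1$ says that $P$ is IDP and $I_P$ is generated by quadratic binomials, and $N_2$ adds that the relations among these binomials are generated by linear ones.
The ring $R_P$ is {\em Koszul} if $K$ has a linear free resolution over $R_P$. This also implies $N_1$.

\subsection{The conjectures of Oda and B{\o}gvad}

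Two long-standing problems on lattice polytopes are the following; see \cite{Bruns} for a survey.

\begin{Conjecture}[Oda]All smooth polytopes are IDP.
\end{Conjecture}

\begin{Conjecture}[B{\o}gvad]\label{Bogvad}
If $P$ is smooth, then quadratic binomials generate $I_P$.
\end{Conjecture}

Oda's conjecture was recently settled in dimension three; see \cite{CL}.
B{\o}gvad's conjecture holds for polygons \cite{Koelman}.
In higher dimensions it is known for special families, among them smooth quiver polytopes of dimension at most four \cite{DJ} and smooth reflexive polytopes of dimension at most nine \cite{reflexive}.
Higashitani and Ohsugi \cite{HO} established both conjectures for nestohedra, using their description as Minkowski sums of unit simplices.

For polytopes without special structure, the basic results concern dilations.
If $Q$ is a lattice $d$-polytope, then $R_{kQ}$ is Koszul for $k\ge d$ \cite{BGT}, and $kQ$ satisfies $N_p$ for $k\ge d-1+p$ \cite{HSS}.
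It is much harder to use the assumption that all edges are long, because such a polytope need not be a multiple of a smaller lattice polytope.
Gubeladze \cite{Gub} proved that edges of length at least $4d(d+1)$ force IDP, and Haase and Hofmann \cite{HH} halved this bound.
To our knowledge, no bound on edge lengths was known to force quadratic generation in arbitrary dimension, even for smooth polytopes.

\subsection{Corner size}

We define the {\em corner size} $c(P)$ as the largest real number $c$ such that
$$
v+[0,c]e_1+\dots+[0,c]e_d\subset P
$$
for every vertex $v$ and all linearly independent edge vectors $e_1,\dots,e_d$ at $v$.
If all edges have length at least $\ell$, then $P$ contains the simplex with vertices $v,v+\ell e_1,\dots,v+\ell e_d$. Hence
\begin{equation}\label{long}
c(P)\ge \ell/d .
\end{equation}
For smooth polytopes only the faces that are simplices matter.
All edges of such a face $F$ have the same length $\ell(F)$, and we show in Proposition~\ref{corner} that
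\begin{equation}\label{smoothcorner}
c(P)=\min\left\{\frac{\ell(F)}{\dim F} : F \text{ is a face of } P \text{ and a simplex},\ \dim F\ge1\right\}.
\end{equation}
In particular, if a smooth polytope has no triangular $2$-face, then its corner size is the length of its shortest edge, whatever the dimension.

\subsection{Results}

Our main result is the following.

\begin{Theorem}\label{main}
Let $P$ be a lattice polytope.
\begin{itemize}
\item[(a)] If $c(P)\ge1$, then $P$ is IDP and $I_P$ is generated in degree at most three.
\item[(b)] If $c(P)\ge p+1$ for an integer $p\ge1$, then $P$ satisfies $N_p$.
\item[(c)] If $P$ is smooth and $c(P)\ge2$, then $R_P$ is Koszul.
\end{itemize}
\end{Theorem}

Combining the theorem with (\ref{long}) and (\ref{smoothcorner}), we obtain three corollaries.

\begin{Corollary}\label{corBogvad}
Let $P$ be a smooth polytope such that, for all $m\ge1$, every face that is an $m$-simplex has edges of length at least $2m$.
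Then the toric ring of $P$ is Koszul, and Conjecture~\ref{Bogvad} holds for $P$.
This applies if all edges have length at least $2d$.
It also applies if $P$ has no triangular $2$-face and no edge of length one.
\end{Corollary}

\begin{Corollary}\label{corflag}
The toric ideal of a smooth polytope without triangular $2$-faces is generated in degree at most three.
If moreover all edges have length at least $p+1$, then $N_p$ holds.
\end{Corollary}

\begin{Corollary}\label{corlong}
Every lattice $d$-polytope whose edges have length at least $(p+1)d$ satisfies $N_p$.
In particular, edges of length at least $2d$ force quadratic generation.
\end{Corollary}

In geometric terms, Corollary~\ref{corlong} is a numerical criterion on any projective toric variety of dimension $d$: a line bundle satisfies $N_p$ once it has degree at least $(p+1)d$ on every invariant curve.
The linear growth in $d$ cannot be avoided, since $(d-2)Q$ need not be IDP \cite{EW}.
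We do not prove Conjecture~\ref{Bogvad} in full.
Polytopes with an edge of length one, or with another small simplex face, lie outside Corollary~\ref{corBogvad}. Thus our results complement those of \cite{HO} and do not contain them.

\subsection{Organization}

Section~\ref{secsmooth} recalls the extremal relations of a smooth polytope and proves (\ref{smoothcorner}).
In Section~\ref{seccover} we show that every average of lattice parallelepipeds, translated arbitrarily, contains a lattice point. We deduce two decomposition results for polytopes with real vertices.
Section~\ref{secdiag} gives a resolution of the diagonal twisted by a real divisor.
Theorem~\ref{main} is proved in Section~\ref{secproof}.
The idea throughout is to split $P$ into real Minkowski summands such as $\frac12P$, and to treat these as if they were lattice polytopes.

\section{Smooth polytopes and extremal relations}\label{secsmooth}

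In this section $P$ is smooth. We refer to \cite{CLS} for toric geometry.

Let $\nu_1,\dots,\nu_n$ be the primitive inner facet normals of $P$, and write $\nu(x)=(\langle\nu_i,x\rangle)_i\in\RR^n$ for $x\in\RR^d$.
We record a vertex of $P$ by the set $\sigma\subset[n]=\{1,\dots,n\}$ of the $d$ facets containing it. Let $\Vc$ be the family of these sets.
The edge vectors $e_{\sigma,i}$ $(i\in\sigma)$ at this vertex form the basis dual to $(\nu_i)_{i\in\sigma}$.
For $b\in\RR^n$ put
$$
P(b)=\{x\in\RR^d : \nu(x)+b\ge0\},\qquad v_\sigma(b)=-\sum_{i\in\sigma}b_ie_{\sigma,i}.
$$
Let $b^P\in\ZZ^n$ be the vector of facet constants of $P$, so that $P=P(b^P)$.
Floors $\lfloor b\rfloor$ are taken coordinatewise, and $\{b_i\}=b_i-\lfloor b_i\rfloor$.
Note that $P(b)$ and $P(\lfloor b\rfloor)$ have the same lattice points.

The vector $b$ is {\em nef} if $v_\sigma(b)\in P(b)$ for all $\sigma\in\Vc$.
It is {\em ample} if in addition $\langle\nu_i,v_\sigma(b)\rangle+b_i>0$ whenever $i\notin\sigma$.
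In the ample case $P(b)$ has the same normal fan as $P$, and its vertices are the $v_\sigma(b)$.

Reid's description of the extremal rays of the Mori cone takes the following form.

\begin{Proposition}[{\cite[Section 2]{Reid}; see also \cite{Cas}}]\label{Reid}
There are finitely many linear relations
$$
\rho:\quad \sum_{i\in I_\rho}\nu_i=\sum_{j\notin I_\rho}a_{\rho,j}\nu_j\qquad(a_{\rho,j}\in\ZZ_{\ge0}),
$$
called the {\em extremal relations}, with the properties below. Here $m_\rho=|I_\rho|-1\ge1$ and $\deg_\rho(b)=\sum_{i\in I_\rho}b_i-\sum_{j\notin I_\rho}a_{\rho,j}b_j$.
\begin{itemize}
\item[(i)] A vector $b\in\RR^n$ is nef (resp.\ ample) if and only if $\deg_\rho(b)\ge0$ (resp.\ $>0$) for all $\rho$.
\item[(ii)] No $I_\rho$ is contained in a member of $\Vc$.
\item[(iii)] For each $\rho$, some face of $P$ is an $m_\rho$-simplex with edges of length $\deg_\rho(b^P)$.
\end{itemize}
\end{Proposition}

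We call $b\in\RR^n$ {\em large} if $\deg_\rho(b)\ge m_\rho$ for all $\rho$.
This property is preserved by adding $\nu(\theta)$ for any $\theta\in\RR^d$.

\begin{Lemma}\label{large}
Let $b\in\RR^n$ be large. Then $\lfloor b\rfloor$ is nef, and
$$
v_\sigma(b)+\sum_{i\in\sigma}[0,1]e_{\sigma,i}\subset P(b)\quad\text{for all }\sigma\in\Vc .
$$
\end{Lemma}

\begin{proof}
The integer $\deg_\rho(\lfloor b\rfloor)$ is greater than $\deg_\rho(b)-|I_\rho|\ge-1$, so it is nonnegative.
Next let $\alpha\in[0,1]^n$ be supported on $\sigma$.
By Proposition~\ref{Reid}\,(ii) we have $\deg_\rho(b-\alpha)\ge m_\rho-|I_\rho\cap\sigma|\ge0$.
Hence $v_\sigma(b)+\sum_{i\in\sigma}\alpha_ie_{\sigma,i}=v_\sigma(b-\alpha)$ lies in $P(b-\alpha)\subset P(b)$.
\end{proof}

\begin{Proposition}\label{corner}
Formula {\rm(\ref{smoothcorner})} holds, and $b^P/c$ is large whenever $0<c\le c(P)$.
\end{Proposition}

\begin{proof}
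Let $\mu$ be the right-hand side of (\ref{smoothcorner}).
A face $F$ that is an $m$-simplex is the $\ell(F)$-th dilation of a unimodular simplex.
If $e_1,\dots,e_m$ are its edge vectors at a vertex $v$, then $v+c(P)(e_1+\dots+e_m)\in F$. This gives $m\,c(P)\le\ell(F)$, and so $c(P)\le\mu$.
Conversely, if $0<c\le\mu$, then $b^P/c$ is large by Proposition~\ref{Reid}\,(iii).
Applying Lemma~\ref{large} to $b^P/\mu$ and rescaling, we get $c(P)\ge\mu$.
\end{proof}

\section{Averages of lattice parallelepipeds}\label{seccover}

By a {\em lattice parallelepiped} in $\RR^d$ we mean a set $[0,1]e_1+\dots+[0,1]e_d$ with $e_1,\dots,e_d\in\ZZ^d$ linearly independent.
Each of its translates contains a lattice point. We show that Minkowski averages keep this property.
The method goes back to Bombieri \cite{Bom}: one produces a holomorphic function that does not vanish at the singular point of a weight.
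It rests on the following form of H\"ormander's theorem.

\begin{Proposition}[{\cite[Section 4.4]{Hor}, \cite[Th\'eor\`eme 5.1]{Dem}}]\label{Hormander}
Let $\Omega\subset\CC^d$ be a pseudoconvex domain. Let $\varphi$ be plurisubharmonic on $\Omega$, and let $\psi$ be smooth and strictly plurisubharmonic.
Suppose that $g$ is a smooth compactly supported $(0,1)$-form with $\bar\partial g=0$ and $\int_\Omega|g|^2e^{-\varphi}dV<\infty$.
Then there is a smooth function $w$ with $\bar\partial w=g$ and $\int_\Omega|w|^2e^{-\varphi-\psi}dV<\infty$.
\end{Proposition}

\begin{Lemma}\label{average}
Let $\Pi_1,\dots,\Pi_r$ be lattice parallelepipeds in $\RR^d$, and let $\lambda_1,\dots,\lambda_r\ge0$ have sum $1$.
Then every translate of $Z=\lambda_1\Pi_1+\dots+\lambda_r\Pi_r$ contains a lattice point.
\end{Lemma}

\begin{proof}
Write $\Pi_j=\sum_{i=1}^d[0,1]e_{ji}$. Fix $z\in\RR^d$ and $0<\varepsilon<1$.
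On $\Omega=(\CC^*)^d$ let $\xi=(\log|t_1|,\dots,\log|t_d|)$ and ${\bf 1}=(1,\dots,1)$. Consider the weights $\psi=\varepsilon\log(1+\|t\|^2)$ and
$$
\varphi=(1-\varepsilon)\sum_{j=1}^r\lambda_j\sum_{i=1}^d\log|1-t^{e_{ji}}|^2+\varepsilon d\log\|t-{\bf 1}\|^2+2\langle z+{\bf 1},\xi\rangle .
$$
For each $j$ the map $t\mapsto(t^{e_{j1}},\dots,t^{e_{jd}})$ is locally biholomorphic. Hence the function $\prod_i|1-t^{e_{ji}}|^{-2(1-\varepsilon)}$ is locally integrable on $\Omega$.
By H\"older's inequality, $e^{-\varphi}$ is locally integrable on $\Omega\setminus\{{\bf 1}\}$.
Near ${\bf 1}$ we have $\varphi\le d\log\|t-{\bf 1}\|^2+O(1)$, so $e^{-\varphi}$ is not integrable on any neighborhood of ${\bf 1}$.

Choose a smooth compactly supported function $\chi$ on $\Omega$ that equals $1$ near ${\bf 1}$, and apply Proposition~\ref{Hormander} to $g=\bar\partial\chi$.
The solution $w$ must vanish at ${\bf 1}$.
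Thus $f=\chi-w$ is holomorphic on $\Omega$, with $f({\bf 1})=1$ and $\int|f|^2e^{-\varphi-\psi}dV<\infty$.

Let $\Delta\subset\RR^d$ be the convex hull of the origin and the unit vectors. Put
$$
Z_\varepsilon=z+(1-\varepsilon)Z+\varepsilon(d+1)\Delta,\qquad h(\xi)=\max_{x\in Z_\varepsilon}\langle x,\xi\rangle .
$$
We have $\log|1-t^e|\le\max(0,\langle e,\xi\rangle)+\log2$. Both $\log\|t-{\bf 1}\|^2$ and $\log(1+\|t\|^2)$ are at most $2\max(0,\xi_1,\dots,\xi_d)+O(1)$.
Therefore $\varphi+\psi\le2h(\xi)+2\langle{\bf 1},\xi\rangle+O(1)$ on $\Omega$.

Expand $f=\sum_{a\in\ZZ^d}f_at^a$ in a Laurent series. Passing to polar coordinates and using Parseval's identity, we get
$$
\sum_{a\in\ZZ^d}|f_a|^2\int_{\RR^d}e^{2\langle a,\xi\rangle-2h(\xi)}\,d\xi<\infty .
$$
If $a\notin Z_\varepsilon$, then the exponent is positive on an open cone, and the integral diverges.
Since $f\ne0$, the polytope $Z_\varepsilon$ contains a lattice point.
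These polytopes are uniformly bounded, so one lattice point lies in $Z_\varepsilon$ for arbitrarily small $\varepsilon$. That point belongs to $z+Z$.
\end{proof}

Our first application concerns arbitrary lattice polytopes. The property it establishes is a variant of Gubeladze's convex normality \cite{Gub,HH}.

\begin{Proposition}\label{cover}
Let $P$ be a lattice polytope with $c(P)\ge1$, and let $\delta=1/c(P)$. Then
$$
(1+\delta)P=(P\cap\ZZ^d)+\delta P .
$$
\end{Proposition}

\begin{proof}
Let $G$ be a nonempty face of $P$, possibly $P$ itself.
A {\em corner} of $G$ is a set $v+\sum_{i=1}^{\dim G}[0,1]e_i$, where $v$ is a vertex of $G$ and the $e_i$ are linearly independent edge vectors of $G$ at $v$.
Since $c(P)\ge1$, every corner of $G$ lies in $G$.
Let $\Zc(G)$ be the family of Minkowski convex combinations of corners of $G$.
Each member of $\Zc(G)$ lies in $G$. It contains a lattice point by Lemma~\ref{average}, applied in the affine hull of $G$.
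Consequently
$$
Y_G=\{y\in\RR^d : y-Z\subset\delta P\text{ for some }Z\in\Zc(G)\}
$$
is a convex subset of $(P\cap\ZZ^d)+\delta P$.
It suffices to show that the sets $Y_G$ cover $(1+\delta)P$.

Let $\kappa=(G_0\subsetneq\dots\subsetneq G_s)$ be a chain of nonempty faces.
Choose a vertex $v$ of $G_0$ and linearly independent edge vectors $e_1,\dots,e_{\dim G_s}$ at $v$ such that, for each $j$, the first $\dim G_j$ of them are edge vectors of $G_j$. Set
$$
y_\kappa=(1+\delta)v+e_1+\dots+e_{\dim G_s}.
$$
By the choice of $\delta$, the parallelepiped $\Pi=\delta v+\sum_i[0,1]e_i$ lies in $\delta G_s$. Hence $y_\kappa\in(1+\delta)G_s$.
For the corner $Z=v+\sum_{i\le\dim G_j}[0,1]e_i$ of $G_j$ we have $y_\kappa-Z\subset\Pi$. Hence $y_\kappa\in Y_{G_j}$ for every $j$.

The chains $\kappa$ index the vertices of the second barycentric subdivision of $(1+\delta)P$, and the vertex indexed by $\kappa$ lies in the relative interior of $(1+\delta)G_s$.
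Extend $\kappa\mapsto y_\kappa$ linearly over each simplex of this subdivision.
The resulting continuous map sends every face of $(1+\delta)P$ into itself.
Its restriction to the boundary is therefore homotopic to the identity of the boundary, so the map is surjective.
A simplex of the subdivision has vertices $\kappa_0\subset\dots\subset\kappa_r$, and its image lies in the convex set $Y_G$ for any $G\in\kappa_0$.
Thus the sets $Y_G$ cover $(1+\delta)P$.
\end{proof}

In the smooth case both summands may have real vertices.

\begin{Proposition}\label{pairs}
Let $P$ be smooth, and let $b,b'\in\RR^n$ be large.
Then every lattice point of $P(\lfloor b\rfloor+\lfloor b'\rfloor)$ is the sum of a lattice point of $P(\lfloor b\rfloor)$ and a lattice point of $P(\lfloor b'\rfloor)$.
\end{Proposition}

\begin{proof}
Let $u$ be such a lattice point. Put $h_i=\langle\nu_i,u\rangle+b_i+b_i'$ and $\tau=\{i : h_i<1\}$.
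Each $h_i-\{b_i\}-\{b'_i\}$ is a nonnegative integer, so $h_i=\{b_i\}+\{b_i'\}$ for $i\in\tau$.

For small $\varepsilon>0$, define $\gamma\in[0,1)^n$ by $\gamma_i=h_i$ for $i\in\tau$ and $\gamma_i=1-\varepsilon$ for $i\notin\tau$. Then
$$
\deg_\rho(b+b'-\gamma)>2m_\rho-(m_\rho+1)\ge0
$$
for all $\rho$, so $b+b'-\gamma$ is ample.
The point $u$ lies in $P(b+b'-\gamma)$, on all the facets indexed by $\tau$.
It is therefore a convex combination of the vertices $v_\sigma(b+b'-\gamma)$ with $\sigma\supset\tau$.
Letting $\varepsilon\to0$, we obtain by compactness a convex combination
$$
u=\sum_{\sigma\supset\tau}\lambda_\sigma\Big(v_\sigma(b)+v_\sigma(b')+\sum_{i\in\tau}(\{b_i\}+\{b_i'\})e_{\sigma,i}+\sum_{i\in\sigma\setminus\tau}e_{\sigma,i}\Big).
$$
Now consider
$$
Z=\sum_{\sigma\supset\tau}\lambda_\sigma\Big(v_\sigma(b)+\sum_{i\in\tau}\{b_i\}e_{\sigma,i}+\sum_{i\in\sigma\setminus\tau}[0,1]e_{\sigma,i}\Big).
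$$
The set $u-Z$ is given by the same formula with $b'$ in place of $b$.
By Lemma~\ref{large} we have $Z\subset P(b)$ and $u-Z\subset P(b')$.

The set $Z$ lies in the affine subspace defined by $\langle\nu_i,x\rangle=-\lfloor b_i\rfloor$ for $i\in\tau$.
This subspace contains a lattice point, because the $\nu_i$ with $i\in\tau$ are part of a lattice basis.
Inside it, $Z$ is a translate of an average of full-dimensional lattice parallelepipeds.
Lemma~\ref{average} gives a lattice point $a\in Z$, and $u=a+(u-a)$ is the required decomposition.
\end{proof}

\section{Twisted resolutions of the diagonal}\label{secdiag}

In this section $P$ is smooth, and $X$ is its toric variety over $K$, with affine charts $U_\sigma$ $(\sigma\in\Vc)$.
For $\beta\in\ZZ^n$ let $\Oc(\beta)$ be the line bundle whose sections over $U_\sigma$ are spanned by the monomials $t^x$ with $\langle\nu_i,x\rangle+\beta_i\ge0$ for all $i\in\sigma$.
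Its global sections are spanned by the lattice points of $P(\beta)$.
We call a sheaf {\em acyclic} if its higher cohomology vanishes.
If $\beta$ is nef, then $\Oc(\beta)$ is globally generated and acyclic, over any field.

The complex below is a version, twisted by a real divisor, of the cellular resolution of the diagonal announced by Bondal \cite{Bondal} and constructed by Hanlon, Hicks and Lazarev \cite{HHL}. See also \cite{BPS}.
We include a proof because we need the twist.

\begin{Proposition}\label{diagonal}
Let $b\in\RR^n$. The structure sheaf of the diagonal in $X\times X$ has a finite left resolution by finite direct sums of line bundles of the form
$$
\Oc(\lfloor b+\nu(\theta)\rfloor)\boxtimes\Oc(\lfloor -b-\nu(\theta)\rfloor),\qquad\theta\in\RR^d .
$$
\end{Proposition}

\begin{proof}
The hyperplanes $\langle\nu_i,\theta\rangle+b_i=k$, for $i\in[n]$ and $k\in\ZZ$, cut $\RR^d$ into polytopes. The resulting cell complex is $\ZZ^d$-periodic, and we orient its cells periodically.
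The vectors $\beta_C=\lfloor b+\nu(\theta)\rfloor$ and $\beta'_C=\lfloor-b-\nu(\theta)\rfloor$ are constant for $\theta$ in the relative interior of a cell $C$.
Put $\mathcal E_C=\Oc(\beta_C)\boxtimes\Oc(\beta'_C)$.
If $D$ is a face of $C$, then $\beta_C\le\beta_D$ and $\beta'_C\le\beta'_D$, so $\mathcal E_C\subset\mathcal E_D$.
For $z\in\ZZ^d$, multiplication by $t^{-z}\otimes t^z$ identifies $\mathcal E_C$ with $\mathcal E_{C+z}$, compatibly with these inclusions.
The cellular boundary therefore defines a finite complex $\mathcal E_\bullet$, where $\mathcal E_j$ is the sum of the $\mathcal E_C$ over the $j$-cells modulo $\ZZ^d$.

The sections of $\mathcal E_\bullet$ over $U_\sigma\times U_{\sigma'}$ are graded by $\deg(t^x\otimes t^{x'})=x+x'$.
Translating the cell, we can write each monomial section of degree $u$ uniquely as $1\otimes t^u\in\mathcal E_C$.
It is regular on $U_\sigma\times U_{\sigma'}$ if and only if $C$ lies in the polyhedron
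$$
Q_u=\{\theta : \langle\nu_i,\theta\rangle+b_i\ge0\ (i\in\sigma),\ \ \langle\nu_i,u-\theta\rangle-b_i\ge0\ (i\in\sigma')\}.
$$
This polyhedron is a union of cells, and the degree $u$ part of our complex is its cellular chain complex.
The homology is $K$ in degree zero if $Q_u\ne\emptyset$, and it vanishes otherwise.

The normal cones of the two vertices intersect in the cone spanned by the $\nu_i$ with $i\in\sigma\cap\sigma'$.
By Farkas' lemma, $Q_u\neq\emptyset$ if and only if $\langle\nu_i,u\rangle\ge0$ for all $i\in\sigma\cap\sigma'$. This says exactly that $t^u$ is regular on $U_\sigma\cap U_{\sigma'}$.
Hence the augmentation $t^x\otimes t^{x'}\mapsto t^{x+x'}$ on $\mathcal E_0$ makes $\mathcal E_\bullet$ a resolution of the diagonal.
\end{proof}

\begin{Corollary}\label{resolve}
Let $b\in\RR^n$, and let $\Fc$ be a vector bundle on $X$ such that $\Fc\otimes\Oc(\lfloor-b-\nu(\theta)\rfloor)$ is acyclic for all $\theta\in\RR^d$.
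Then $\Fc$ has a finite left resolution by finite direct sums of line bundles $\Oc(\lfloor b+\nu(\theta)\rfloor)$.
\end{Corollary}

\begin{proof}
Tensor the resolution in Proposition~\ref{diagonal} with the pullback of $\Fc$ from the second factor, and push it forward to the first factor.
No term has higher direct images, so exactness is preserved.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secproof}

Let $A=P\cap\ZZ^d$. For $T\subset A$ write $\Sigma T$ for the sum of the elements of $T$.
For a real number $s\ge0$ and a real point $y\in sP$, define the simplicial complex
$$
\Gamma(y,s)=\{T\subset A : |T|\le s,\ \ y-\Sigma T\in(s-|T|)P\}.
$$
Suppose that $k$ is an integer and $u\in kP\cap\ZZ^d$. Then the Koszul complex of the $S$-module $R_P$ in multidegree $(u,k)$ is the augmented chain complex of $\Gamma(u,k)$, shifted by one. Hence (cf.\ \cite{BH})
\begin{equation}\label{tor}
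\Tor_i^S(R_P,K)_k\cong\bigoplus_{u\in kP\cap\ZZ^d}\widetilde H_{i-1}(\Gamma(u,k);K).
\end{equation}
Allowing real $y$ and $s$ makes the following induction possible.
It is an elementary toric counterpart of the subadditivity of Frobenius amplitude \cite{Ara}, and of the use of fractional polarizations for syzygies of abelian varieties \cite{LPP,Cau}.

\begin{Proposition}\label{homology}
Suppose that $(1+\delta)P=A+\delta P$ for some real $\delta>0$.
Let $q\ge1$ be an integer. If $s\ge q(1+\delta)$ and $y\in sP$, then $\widetilde H_j(\Gamma(y,s);K)=0$ for all $j\le q-2$.
\end{Proposition}

\begin{proof}
We use induction on $q$. Put $s'=s-1-\delta$.
If $q=1$, then $y\in(1+\delta)P+s'P=A+(s-1)P$. So $\Gamma(y,s)$ has a vertex, as required.

Let $q\ge2$. By induction only $j=q-2$ has to be treated.
Let $\Gamma'$ be the $(q-2)$-skeleton of $\Gamma(y,s)$.
Each $T\in\Gamma'$ satisfies $|T|\le q-1\le s'$, and $(s-|T|)P=(1+\delta)P+(s'-|T|)P$. Therefore
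$$
X_T=\{x\in(1+\delta)P : y-x-\Sigma T\in(s'-|T|)P\}
$$
is a nonempty polytope. Moreover $X_T\subset X_{T'}$ whenever $T'\subset T$.
Triangulate $X_\emptyset$ so that every $X_T$ is a subcomplex.
For a nonempty simplex $C$ of this triangulation, with barycenter $x_C$, let $\Gamma_C=\{T\in\Gamma' : C\subset X_T\}$.
This is the $(q-2)$-skeleton of $\Gamma(y-x_C,s')$.
Since $s'\ge(q-1)(1+\delta)$, the induction hypothesis shows that $\widetilde H_j(\Gamma_C)=0$ for $j\ne q-2$.

Consider the double complex with basis $\{C\otimes T : T\in\Gamma',\ C\subset X_T\}$, where $C\otimes T$ has bidegree $(\dim C,|T|-1)$ and the differentials are the two simplicial boundaries.
Each $X_T$ is contractible, so the total complex computes $\widetilde H_\bullet(\Gamma')$.
If we instead take homology in $T$ first, then only the row $q-2$ survives.
In total degree $q-2$, this shows that the natural map
$$
\bigoplus_{\dim C=0}\widetilde H_{q-2}(\Gamma_C)\longrightarrow\widetilde H_{q-2}(\Gamma')
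$$
is surjective. The map $\widetilde H_{q-2}(\Gamma')\to\widetilde H_{q-2}(\Gamma(y,s))$ is surjective as well.

It remains to show that the cycles of each $\Gamma_C$ are boundaries in $\Gamma(y,s)$.
By hypothesis there is $a\in A$ with $x_C-a\in\delta P$.
If $T\in\Gamma_C$ and $a\notin T$, then
$$
y-a-\Sigma T=(x_C-a)+(y-x_C-\Sigma T)\in(s-1-|T|)P ,
$$
so $T\cup\{a\}\in\Gamma(y,s)$.
Thus $\Gamma_C$ lies in the closed star of $a$ in $\Gamma(y,s)$, which is a cone.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
In all three parts $c(P)\ge1$.
Apply Propositions~\ref{cover} and \ref{homology} with $q=i+1$. By (\ref{tor}) we obtain, for all $i\ge0$,
\begin{equation}\label{bound}
\Tor_i^S(R_P,K)_k=0\qquad\text{whenever}\qquad k\ge(i+1)\Big(1+\frac1{c(P)}\Big).
\end{equation}

(a) For $i=0$, (\ref{bound}) says that the $S$-module $R_P$ has no minimal generator of degree at least two. It has none of degree one either. Hence $R_P=S/I_P$, and $P$ is IDP.
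For $i=1$, (\ref{bound}) says that $I_P$ has no minimal generator of degree at least four.

(b) By (a), $P$ is IDP. If $i\le p$, then $(i+1)(1+1/c(P))\le i+2$. So (\ref{bound}) gives $N_p$.

(c) We construct a linear resolution from iterated kernel bundles, as in \cite{Par}.
Let $\Lc=\Oc(b^P)$, so that $R_P=\bigoplus_{k\ge0}H^0(X,\Lc^k)$.
Call a line bundle {\em admissible} if it is isomorphic to $\Oc(\lfloor b\rfloor)$ for some large $b\in\RR^n$.
For admissible $\Nc$ and $\Nc'$ we have the following.
\begin{itemize}
\item The bundle $\Nc$ is globally generated, and both $\Nc$ and $\Nc'\otimes\Nc$ are acyclic (Lemma~\ref{large}).
\item The multiplication $H^0(\Nc')\otimes H^0(\Nc)\to H^0(\Nc'\otimes\Nc)$ is surjective (Proposition~\ref{pairs}).
\end{itemize}
Since $c(P)\ge2$, the vector $b=b^P/2$ is large by Proposition~\ref{corner}.
So the bundles $\Nc_\theta=\Oc(\lfloor b+\nu(\theta)\rfloor)$ for $\theta\in\RR^d$ are admissible, as are the powers $\Lc^k$ for $k\ge1$.

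Call a vector bundle $\Fc$ {\em good} if $\Fc\otimes\Lc^{-1}\otimes\Nc$ is acyclic for every admissible $\Nc$. For instance, $\Lc$ is good.

Let $\Fc$ be good. Since $\Oc(\lfloor-b-\nu(\theta)\rfloor)=\Lc^{-1}\otimes\Nc_{-\theta}$, Corollary~\ref{resolve} provides a finite resolution $\Fc_\bullet\to\Fc$ by direct sums of admissible bundles.
In particular $\Fc$ is globally generated, and there is an exact sequence of vector bundles
\begin{equation}\label{kernel}
0\longrightarrow\Mc\longrightarrow H^0(\Fc)\otimes\Oc_X\longrightarrow\Fc\longrightarrow0
\end{equation}
with $H^0(\Mc)=0$.

Let $\Nc$ be admissible. All terms of $\Fc_\bullet\otimes\Nc$ are acyclic.
Splitting the resolution into short exact sequences, we see that $\Fc\otimes\Nc$ is acyclic and that $H^0(\Fc_0\otimes\Nc)\to H^0(\Fc\otimes\Nc)$ is surjective.
The map $H^0(\Fc_0)\otimes H^0(\Nc)\to H^0(\Fc_0\otimes\Nc)$ is surjective too. Hence so is
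\begin{equation}\label{mult}
H^0(\Fc)\otimes H^0(\Nc)\longrightarrow H^0(\Fc\otimes\Nc).
\end{equation}
Tensoring (\ref{kernel}) with $\Nc$ now shows that $\Mc\otimes\Nc$ is acyclic.
As $\Nc$ was arbitrary, the bundle $\Fc'=\Mc\otimes\Lc$ is again good.

Let $M(\Fc)$ be the graded $R_P$-module $\bigoplus_{k\ge0}H^0(\Fc\otimes\Lc^k)$.
By (\ref{kernel}), and by the surjectivity of (\ref{mult}) for $\Nc=\Lc^k$, the sequence
$$
0\longrightarrow M(\Fc')(-1)\longrightarrow H^0(\Fc)\otimes R_P\longrightarrow M(\Fc)\longrightarrow0
$$
is exact. Since $\Fc'$ is good, we may iterate. Thus $M(\Fc)$ has a linear free resolution for every good $\Fc$.
Finally, $M(\Lc)(-1)$ is the graded maximal ideal of $R_P$. Therefore $R_P$ is Koszul.
\end{proof}

\end{document}
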